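\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Ca}{\mathrm{Ca}}
\newcommand{\Rey}{\mathrm{Re}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\sym}{\nabla^{\mathrm s}}

\title{Steady gas fingers and Bretherton's law for a viscous liquid with surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A gas finger advancing through a liquid-filled tube leaves a film on the wall. In 1961 Bretherton predicted, by matched asymptotic expansions, that the thickness of this film is proportional to the power $2/3$ of the capillary number $\Ca$. We prove this law from the free boundary Navier--Stokes equations, in a circular tube and in a plane channel. The liquid is eliminated through a normal hydrodynamic boundary operator, which we estimate uniformly as the film thickness tends to zero. Coupling this operator to the curvature, we construct a steady convex finger for all sufficiently small capillary and Reynolds numbers. We obtain Bretherton's film thickness with error $O(\Ca^{4/3})$ and his pressure drop with error $O(\Ca)$. Both formulas hold for every thin-film solution that satisfies a set of geometric bounds not involving $\Ca$.
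\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

When a gas displaces a wetting liquid from a narrow tube, part of the liquid stays on the wall. This happens in the reopening of lung airways, in the motion of foams through porous rock, and in the coating of capillaries. The deposited film determines how much faster the gas travels than the liquid, and how much pressure is needed to drive it. It was measured by Fairbrother and Stubbs \cite{FS} and by Taylor \cite{Taylor}.

The standard theory is due to Bretherton \cite{Bretherton}, and it rests on the same matching argument as the dip-coating theory of Landau and Levich \cite{LL}. The nose of the finger is treated as a static hemisphere. The film is described by the lubrication equation
\begin{equation}\label{eq:LL}
H'''=\frac{H-1}{H^3},\qquad H(-\infty)=1.
\end{equation}
Equating the curvatures of the two pieces gives, for the ratio $b$ of film thickness to tube radius,
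\begin{equation}\label{eq:law0}
b\sim A\,(3\Ca)^{2/3},\qquad A=H''(+\infty)\approx0.643,
\end{equation}
where $\Ca$ is the capillary number. Park and Homsy \cite{PH} made the expansion systematic in a channel. The steady semi-infinite finger, now called the Bretherton problem, has been computed numerically \cite{RS,Heil}, and empirical corrections to \eqref{eq:law0} are known \cite{AQ}.

The mathematical literature covers parts of this picture. Third-order equations of the type \eqref{eq:LL} are studied in \cite{TS,Troy}. G\"unther and Prokert \cite{GP} justified the lubrication approximation of Stokes flow for layers that are thin everywhere, and Stevenson and Tice \cite{ST} constructed Navier--Stokes bores in a shallow layer from a reduced ordinary differential equation. Steady and traveling free surface flows with a layer of fixed thickness were constructed in \cite{Pukh,NP,LT,BN}. In the Bretherton problem the thickness is an unknown that tends to zero with $\Ca$, the film is attached to a region of unit size, and the limiting interface touches the wall. We know of no earlier proof that the finger exists, nor of a proof of \eqref{eq:law0} from the Stokes or Navier--Stokes equations.

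Our starting point is an idea used by Ammari, Fu, Jing, and Li \cite{AFJL} for the acoustic resonances of bubbles. They replace the viscous liquid by its normal Neumann-to-Dirichlet operator, which sends a normal traction to the normal velocity. They couple this scalar operator to the linearized curvature, and they read off the leading-order law from a limit of the operator. A related operator is used for traveling waves in \cite{BN}. We work with the inverse map, from normal velocity to normal traction, at zero frequency and on an unknown interface $\Gamma$. Let $\cD_\Gamma$ be the derivative, along the meridian, of the normal traction needed to translate $\Gamma$ at unit speed. The free boundary problem is then the scalar equation
\begin{equation}\label{eq:scalar0}
\partial_sK=\Ca\,\cD_\Gamma ,
\end{equation}
where $K$ is the sum of the principal curvatures. Solving first with a slip condition and then updating the surface from the normal stress is a classical scheme \cite{Pukh}. What is needed here is control of $\cD_\Gamma$ as the geometry degenerates.

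We prove that
\[
\cD_\Gamma=\frac{3(y-b)}{y^3}\bigl(1+O(y)\bigr)
\]
on the whole interface, uniformly in $b$, where $y$ is the distance to the wall (Proposition \ref{prop:traction}). Since the error is relative, no matching is required. With $y$ as the independent variable, the leading part of \eqref{eq:scalar0} is an order-reversing map that is homogeneous of degree $-1/2$, and such maps contract ratios \cite{Thompson}. This gives a steady convex finger for every small $\Ca$ (Theorem \ref{thm:existence}). It also gives Bretherton's formulas for the film thickness and the pressure drop, with error bounds, for every solution in a geometric class (Theorem \ref{thm:law}). Inertia is included for Reynolds numbers below a fixed constant. We do not prove uniqueness, and we do not treat bubbles of finite length.

Section \ref{sec:setup} formulates the problem. Section \ref{sec:analysis} constructs the operator $\cD_\Gamma$ and proves the two theorems. Section \ref{sec:example} restates the results in physical units, and Section \ref{sec:discussion} discusses what remains open. The two appendices contain the estimates for the Stokes system in the film.

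\section{Problem set-up}\label{sec:setup}

\subsection{Physical setting}

An incompressible liquid of density $\varrho$ and viscosity $\mu$ fills a circular tube of radius $R$ (dimension $d=3$) or a plane channel of half-width $R$ (dimension $d=2$). A semi-infinite gas finger moves along the axis at constant speed $U$. The gas is inviscid and its pressure is taken to be zero. The interface has constant surface tension $\sigma$, the liquid sticks to the wall, and gravity is neglected. Far behind the nose the film is at rest, and far ahead the flow is of Poiseuille type.

\subsection{Nondimensionalization and the mathematical formulation}

We measure lengths in units of $R$, velocities in units of $U$, and stresses in units of $\mu U/R$. The capillary and Reynolds numbers are
\[
\Ca=\frac{\mu U}{\sigma},\qquad \Rey=\frac{\varrho UR}{\mu}.
\]
Let $(x,\mathbf r)\in\mathbb R\times\mathbb R^{d-1}$ be coordinates moving with the finger, and put
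\[
r=|\mathbf r|,\qquad y=1-r,\qquad m=d-2\in\{0,1\}.
\]
The wall is $\{y=0\}$. A function or vector field is called \emph{symmetric} if it is invariant under the action of $O(d-1)$ on $\mathbf r$. We fix $\alpha\in(0,1)$.

A \emph{finger} with film thickness $b\in(0,1)$ is a $C^{3,\alpha}$ hypersurface $\Gamma=\{x=X(r),\ r<1-b\}$ such that $X(0)=0$, $X'<0$ on $(0,1-b)$, and $X(r)\to-\infty$ as $r\to1-b$. Its nose is the origin. The liquid occupies the part $\Omega$ of $\{r<1\}$ that lies outside the gas region $\{r<1-b,\ x\le X(r)\}$. The unit normal pointing into the liquid is
\[
n=\sin\theta\,e_x+\cos\theta\,e_r,\qquad 0<\theta\le\pi/2 .
\]
Let $s$ be arclength on the meridian, increasing toward the nose, so that $dy/ds=\sin\theta$. The curvature of the meridian and the sum of the principal curvatures are
\begin{equation}\label{eq:curv}
\kappa=\partial_s\theta=\frac{d}{dr}\cos\theta,\qquad
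K=\kappa+\frac{m\cos\theta}{r}=r^{-m}\frac{d}{dr}(r^m\cos\theta).
\end{equation}

Let $v$ be the velocity relative to the wall, $p$ the pressure, $\sym v=\frac12(\nabla v+\nabla v^\top)$, and $T(v,p)=2\sym v-pI$. The flow satisfies
\begin{equation}\label{eq:flow}
\left\{\begin{aligned}
&\Rey\,\bigl((v-e_x)\cdot\nabla\bigr)v=\Delta v-\nabla p,\qquad\nabla\cdot v=0&&\text{in }\Omega,\\
&v=0&&\text{on }\{y=0\},\\
&v\cdot n=e_x\cdot n,\qquad (T(v,p)n)_{\tan}=0&&\text{on }\Gamma,\\
&v\in H^1(\Omega\cap\{x<0\}),\qquad v-v_P\in H^1(\Omega\cap\{x>0\}).
\end{aligned}\right.
\end{equation}
Here $v_P=\frac{d+1}{2}(1-b)^{d-1}(1-r^2)e_x$ is the Poiseuille flow that carries the displaced volume. The remaining interface condition is the balance of normal stress,
\begin{equation}\label{eq:normal}
\Ca\;n\cdot T(v,p)n=K\qquad\text{on }\Gamma .
\end{equation}
Solutions are classical: $v$ is $C^2$ and $p$ is $C^1$ up to the boundary. Given $\Ca$ and $\Rey$, the unknowns are $b$, $\Gamma$, $v$, and $p$.

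\subsection{The thin-film regime}

We write $f\asymp g$ if $f/g$ lies between two positive constants. On $\Gamma$ we put
\[
\rho=y-b .
\]
For a function $f$ on the meridian, we use the local H\"older seminorm
\[
[f](s)=\sup_{0<|s'-s|\le y(s)/2}\ y(s)^\alpha\,\frac{|f(s')-f(s)|}{|s'-s|^\alpha}.
\]

\begin{definition}\label{def:adm}
Let $M\ge1$. A finger is \emph{$M$-admissible} if, along its meridian,
\begin{equation}\label{eq:adm}
\frac1M\frac{\rho}{\sqrt y}\le\sin\theta\le M\frac{\rho}{\sqrt y},\qquad
0\le\kappa\le M\frac\rho y,\qquad
|\partial_sK|+[\partial_sK]\le M\frac{\rho}{y^2}.
\end{equation}
\end{definition}

An admissible finger is convex. For $y\ge2b$, the first two conditions describe a cap of bounded curvature with slope of order $\sqrt y$. For $y\le2b$, they say that the film relaxes exponentially to the thickness $b$. The definition does not involve $\Ca$.

We study the regime $\Ca\ll1$ with $\Rey$ below a small constant. For a given liquid and tube, the ratio $\Rey/\Ca=\varrho\sigma R/\mu^2$ is independent of $U$, so this regime contains all sufficiently slow fingers. For orientation, an oil with $\mu=0.1\,\mathrm{Pa\cdot s}$, $\sigma=0.02\,\mathrm{N/m}$, and $\varrho=10^3\,\mathrm{kg/m^3}$ has $\Ca=\Rey=10^{-3}$ when $R=0.5\,\mathrm{mm}$ and $U=0.2\,\mathrm{mm/s}$.

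\section{Analysis of the steady fingers}\label{sec:analysis}

\subsection{The normal hydrodynamic traction operator}\label{sec:operator}

In this subsection $\Gamma$ is a given $M$-admissible finger. Constants depend only on $M$, $d$, and $\alpha$. In particular, they are independent of $b$.

Let $h(x)$ be the value of $y$ on $\Gamma$ at the abscissa $x<0$, and let $h(x)=1$ for $x\ge0$. We extend $\rho$ to $\Omega$ by $\rho=h(x)-b$, and we set
\[
y_*=(4M)^{-2},\qquad \ell(x)=\min\{h(x),y_*\}.
\]
We assume $b\le y_*/4$. The regions $\{h\le3y_*\}$ and $\{h\ge y_*/2\}$ are called the \emph{film} and the \emph{core}. By \eqref{eq:adm}, $\theta\le\pi/6$ where $h\le4y_*$, and $|\partial_s\log\rho|\le M/\sqrt y$. Hence $\ell$ and $\rho$ vary by at most a constant factor on each slab $\{|x'-x|<\ell(x)/2\}$. For a function $f$ on $\Omega$ or on $\Gamma$, let
\[
\|f\|_{j,x}=\sum_{i\le j}\ell(x)^i\sup|\nabla^if|+\ell(x)^{j+\alpha}\,|\nabla^jf|_{C^\alpha},
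\]
where the suprema and the H\"older seminorm are taken over this slab, and derivatives on $\Gamma$ are tangential. We write $f=\cO_j(\phi)$ if $\|f\|_{j,x}\le C\phi(x)$ for all $x$ under consideration.

In the film, $h'=\tan\theta$, $h''=\kappa/\cos^3\theta$, and $\kappa=K-m\cos\theta/r$. Thus \eqref{eq:adm} gives
\begin{equation}\label{eq:hbounds}
h=\cO_3(h),\qquad h'=\cO_2(\rho h^{-1/2}),\qquad h''=\cO_1(\rho h^{-1}).
\end{equation}
In the core, $\ell\asymp\rho\asymp1$, and the part with $x\le0$ has bounded length. The principal curvatures lie in $[0,M]$, because $\cos\theta=\int_0^r\kappa\,dr$. The function $K$ is bounded in $C^{1,\alpha}$ there; note that $\partial_sK$ vanishes at the nose by symmetry. By convexity and the Schauder estimates for the mean curvature equation \cite[Chapter 6]{GT}, the interface is uniformly $C^{3,\alpha}$ in the core.

Let
\[
\cW=\{w\in H^1(\Omega;\mathbb R^d):\ \nabla\cdot w=0,\ \ w=0\text{ on the wall},\ \ w\cdot n=0\text{ on }\Gamma\},
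\]
and define
\begin{align*}
\|w\|_*&=\sup_x\rho(x)^{-1}\|w\|_{2,x}+\|\nabla w\|_{L^2(\Omega)},\\
\|(F,G)\|_{**}&=\sup_x\rho(x)^{-1}\bigl(\ell(x)^2\|F\|_{0,x}+\ell(x)\|G\|_{1,x}\bigr)+\|F\|_{L^2(\Omega\cap\{x>0\})}.
\end{align*}
The next two lemmas are proved in Appendices \ref{app:linear} and \ref{app:lub}.

\begin{lemma}\label{lem:linear}
Let $b$ be sufficiently small, depending on $M$. Let $F$ be a symmetric field on $\Omega$ and $G$ a symmetric tangential field on $\Gamma$, with $\|(F,G)\|_{**}<\infty$. Then the problem
\begin{equation}\label{eq:linear}
-\Delta w+\nabla\pi=F\ \text{ in }\Omega,\qquad (T(w,\pi)n)_{\tan}=G\ \text{ on }\Gamma
\end{equation}
has a unique solution $w\in\cW$. It is symmetric, and
\[
\|w\|_*+\sup_x\rho(x)^{-1}\ell(x)^2\|\nabla\pi\|_{0,x}\le C\|(F,G)\|_{**}.
\]
\end{lemma}

\begin{lemma}\label{lem:lub}
There is a symmetric pair $(V,P)$ with $\nabla\cdot V=0$, $V=0$ on the wall, and $V\cdot n=e_x\cdot n$ on $\Gamma$, which equals $v_P$ and its pressure for $x\ge2$, and which satisfies
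\[
V=\cO_2(\rho/\ell),\qquad \Delta V-\nabla P=\cO_0(\rho/\ell^2),\qquad (T(V,P)n)_{\tan}=\cO_1(\rho/\ell).
\]
Moreover, $E=\partial_s\bigl(n\cdot T(V,P)n\bigr)-3\rho/y^3$ satisfies $|E|+[E]\le C\rho/y^2$.
\end{lemma}

\begin{proposition}\label{prop:traction}
For every $M$ there are $b_M,\Rey_M>0$ with the following property. If $\Gamma$ is $M$-admissible, $b\le b_M$, and $0\le\Rey\le\Rey_M$, then \eqref{eq:flow} has exactly one solution, up to a constant in $p$. It is symmetric, $v=\cO_2(\rho/\ell)$, and $\|v-V\|_*\le C$. The function
\[
\cD_\Gamma:=\partial_s\bigl(n\cdot T(v,p)n\bigr)
\]
vanishes at the nose, and
\begin{equation}\label{eq:traction}
\cD_\Gamma=\frac{3\rho}{y^3}(1+e),\qquad |e|+[e]\le Cy\qquad\text{for }b<y\le1 .
\end{equation}
\end{proposition}

\begin{proof}
Write $v=V+w$ and $p=P+\pi$. Since $\rho$ decays exponentially as $x\to-\infty$, the field $V$ belongs to $H^1(\Omega\cap\{x<0\})$. So \eqref{eq:flow} is equivalent to \eqref{eq:linear} for $w\in\cW$, with
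\[
F=\Delta V-\nabla P-\Rey\,\mathcal Q(w),\qquad G=-(T(V,P)n)_{\tan},
\]
where $\mathcal Q(w)=((V+w-e_x)\cdot\nabla)(V+w)$. We have $V-e_x=\cO_0(1)$ and $\nabla V=\cO_0(\rho/\ell^2)$. Also $\Delta V-\nabla P$ and $\mathcal Q(0)$ vanish for $x\ge2$. Therefore $\|(\mathcal Q(0),0)\|_{**}\le C$ and
\[
\|(\mathcal Q(w)-\mathcal Q(\tilde w),0)\|_{**}\le C(1+\|w\|_*+\|\tilde w\|_*)\|w-\tilde w\|_* .
\]
For small $\Rey$, Lemmas \ref{lem:linear} and \ref{lem:lub} and the contraction principle give a symmetric solution with $\|w\|_*\le C$ and $\nabla\pi=\cO_0(\rho/\ell^2)$. The contribution of $(w,\pi)$ to $\cD_\Gamma$ then obeys the same bound as $E$, which proves \eqref{eq:traction}. By symmetry, $\cD_\Gamma$ vanishes at the nose.

Let $\tilde v$ be another solution, and put $\varphi=\tilde v-v\in\cW$. Fields of bounded support are dense in $\cW$ (see Appendix \ref{app:linear}), and $H^1(\Omega)\subset L^4(\Omega)$. So we may test the difference of the two equations with $\varphi$. The transport term $\int((\tilde v-e_x)\cdot\nabla\varphi)\cdot\varphi$ vanishes, since $\tilde v-e_x$ is tangent to $\partial\Omega$. Using \eqref{eq:korn}, \eqref{eq:poincare}, and $|\nabla v|\le C\ell^{-2}$, we get
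\[
\|\nabla\varphi\|_{L^2}^2\le\Rey\int_\Omega|\nabla v||\varphi|^2\le C\,\Rey\,\|\nabla\varphi\|_{L^2}^2 .
\]
Hence $\varphi=0$ for small $\Rey$.
\end{proof}

Since $\Gamma$ is connected and $p$ is determined only up to a constant, condition \eqref{eq:normal} can be satisfied if and only if
\begin{equation}\label{eq:scalar}
\partial_sK=\Ca\,\cD_\Gamma .
\end{equation}

\subsection{The equation on the meridian}

We now use $y$ as the independent variable, beginning with the model equation \eqref{eq:LL}.

\begin{lemma}\label{lem:model}
There is a unique continuous function $Q$ on $(1,\infty)$ such that $Q(Y)\asymp Y^{-5/2}$ and
\begin{equation}\label{eq:Q}
Q(Y)=\frac{Y-1}{Y^3\sqrt{2W(Y)}},\qquad W(Y)=\int_1^Y(Y-t)Q(t)\,dt .
\end{equation}
\end{lemma}

\begin{proof}
If $Q\asymp Y^{-5/2}$, then $W'\asymp(Y-1)/Y$ and $W\asymp(Y-1)^2/Y$. So the right-hand side of \eqref{eq:Q} is again $\asymp Y^{-5/2}$. The set of such $Q$ is complete for the metric $\sup|\log(Q_1/Q_2)|$. If $e^{-c}\le Q_1/Q_2\le e^c$, then $W_1/W_2$ obeys the same bounds, and the ratio of the right-hand sides lies in $[e^{-c/2},e^{c/2}]$. The contraction principle applies.
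\end{proof}

The solution of $H'=\sqrt{2W(H)}$ with $H>1$ is increasing and satisfies \eqref{eq:LL}. Thus it is the profile of Landau, Levich, and Bretherton. Define
\begin{equation}\label{eq:AB}
A=\int_1^\infty Q\,dY=H''(+\infty),\qquad
B=\int_1^\infty YQ\,dY=\lim_{\xi\to+\infty}\Bigl(HH''-\tfrac12H'^2\Bigr)(\xi).
\end{equation}
For $b>0$ and $y>b$, put
\[
q_0(y)=\frac{Q(y/b)}{Ab},\qquad k_0(y)=\int_b^yq_0,\qquad J_0(y)=\int_b^yk_0=\frac bAW(y/b),\qquad \Lambda=\Bigl(\frac bA\Bigr)^{3/2}.
\]
Then, with absolute constants,
\begin{equation}\label{eq:q0}
q_0=\frac{\Lambda\rho}{y^3\sqrt{2J_0}}\asymp\frac{b^{3/2}}{y^{5/2}},\qquad k_0\asymp\frac\rho y,\qquad J_0\asymp\frac{\rho^2}y,\qquad\int_b^\infty q_0=1 .
\end{equation}
We shall use repeatedly that a relative error $O(y)$ in $q_0$ produces a relative error $O(b)$ in its primitives:
\begin{equation}\label{eq:moment}
\int_b^yt\,q_0(t)\,dt\le Cb\,k_0(y),\qquad\int_b^y(y-t)\,t\,q_0(t)\,dt\le Cb\,J_0(y).
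\end{equation}
The first inequality is clear for $y\le2b$. For $y\ge2b$ it follows from $k_0\asymp1$ and $\int_b^\infty tq_0\,dt=Bb/A$. The second follows from the first by integration.

The next lemma recovers the interface from $q=dK/dy$.

\begin{lemma}\label{lem:meridian}
Let $b<1/4$ and $q\in L^1(b,1)$. Put
\[
k(y)=\int_b^yq,\qquad J(y)=\int_b^yk,\qquad K=\frac m{1-b}+k .
\]
Let $c$ solve $r^{-m}\frac d{dr}(r^mc)=K$ with $c=1$ at $y=b$.
\begin{itemize}
\item[(a)] The function $r^mc$ vanishes at $r=0$ if and only if
\begin{equation}\label{eq:closure}
\int_b^1q(y)(1-y)^{m+1}\,dy=(1-b)^m .
\end{equation}
In that case $c=r^{-m}\int_0^rK\,r^m\,dr$.
\item[(b)] If $|k|\le L\rho/y$, then for $y\le1/2$, with constants depending only on $L$,
\begin{equation}\label{eq:slope}
1-c=J+O(\rho^2),\qquad1-c^2=2J+O(\rho^2),\qquad\frac{dc}{dr}=k+O(\rho).
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
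Integration gives, for $m\in\{0,1\}$,
\[
r^m(1-c)=\int_b^y(1-t)^mk(t)\,dt-\frac{m\rho^2}{2(1-b)} .
\]
Setting $y=1$ and exchanging the order of integration proves (a). Under the assumption of (b), $\int_b^y|k|\le L\rho^2/y$. This gives the first formula in \eqref{eq:slope}. The second follows because $(1-c)^2=O(\rho^4/y^2)=O(\rho^2)$. The third follows from $dc/dr=k+m\bigl((1-b)^{-1}-c/r\bigr)$.
\end{proof}

For an admissible finger, $K\to m/(1-b)$ as $y\to b$. By \eqref{eq:curv} and \eqref{eq:adm}, Lemma \ref{lem:meridian} applies with $q=dK/dy$ and $c=\cos\theta$, condition \eqref{eq:closure} holds, and $|k|\le C\rho/y$. Define
\[
g=\frac{\sqrt{2J_0}}{\sin\theta}.
\]
The first two conditions in \eqref{eq:adm}, together with \eqref{eq:q0}, give
\begin{equation}\label{eq:gbound}
g\asymp1,\qquad|y\,\partial_s\log g|=y\Bigl|\frac{k_0\sin\theta}{2J_0}-\kappa\cot\theta\Bigr|\le C .
\end{equation}
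If in addition $J\asymp J_0$, then
\begin{equation}\label{eq:gJ}
g=(J_0/J)^{1/2}+O(y)\qquad\text{for }b<y\le1 .
\end{equation}
For $y\le1/2$ this follows from \eqref{eq:slope}, since $\rho^2\asymp yJ_0$. For $y\ge1/2$ it holds because both terms are bounded. Finally, by \eqref{eq:q0}, the estimate \eqref{eq:traction} can be written as
\begin{equation}\label{eq:traction2}
\frac{\cD_\Gamma}{\sin\theta}=\frac{3}{\Lambda}\,q_0\,g\,(1+e).
\end{equation}

\subsection{Existence and asymptotic analysis}

\begin{theorem}\label{thm:existence}
Let $d\in\{2,3\}$. There are $M_0,\Ca_0,\Rey_0>0$ such that, for all $0<\Ca\le\Ca_0$ and $0\le\Rey\le\Rey_0$, the problem \eqref{eq:flow}--\eqref{eq:normal} has a solution whose interface is a strictly convex, $M_0$-admissible finger with $b\asymp\Ca^{2/3}$.
\end{theorem}

\begin{proof}
We apply the Schauder--Tychonoff theorem to the pair formed by $b$ and a normalized derivative of the curvature. Put
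\[
b_*=A(2\Ca)^{2/3},\qquad I=[b_*/2,\,3b_*].
\]
For $b\in I$ we use the variable $t=\rho/(1-b)\in(0,1]$. Then $t\asymp\rho$ and $b_*+t\asymp y$. Define
\[
\operatorname{dist}(t,t')=\Bigl|\int_t^{t'}\frac{d\tau}{\tau\sqrt{b_*+\tau}}\Bigr| .
\]
For a constant $N\ge2$ to be chosen, let $\cK$ be the set of $u\in C((0,1])$ such that
\[
u(1)=0,\qquad1-N(b_*+t)\le u(t)\le2+N(b_*+t),\qquad|u(t)-u(t')|\le N\operatorname{dist}(t,t')^\alpha .
\]
This set is convex and contains $1-t$. It is compact for locally uniform convergence, by the Arzel\`a--Ascoli theorem. In the rest of the proof, $o(1)$ refers to $\Ca\to0$ with $N$ fixed, uniformly on $\cK\times I$. Constants denoted by $C$, or implied by $O$ and $\asymp$, are independent of $N$ once $\Ca$ is small in terms of $N$.

\smallskip
\emph{Step 1. The finger associated with $(u,b)\in\cK\times I$.}
Put $q=a\,q_0u$, where the number $a$ is determined by \eqref{eq:closure}. By \eqref{eq:q0} and \eqref{eq:moment},
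\[
1-o(1)\le\int_b^1q_0u\,(1-y)^{m+1}dy\le2+o(1).
\]
Hence $a$ is well defined and $2/5\le a\le6/5$. Let $k,J,K,c$ be as in Lemma \ref{lem:meridian}. Using \eqref{eq:moment} again, we find
\begin{equation}\label{eq:ratio}
a-o(1)\le\frac k{k_0}\le2a+o(1),\qquad a-o(1)\le\frac J{J_0}\le2a+o(1).
\end{equation}
By \eqref{eq:slope}, there is an absolute constant $y_1>0$ such that
\[
1-c\asymp\rho^2/y,\qquad dc/dr\asymp\rho/y\qquad\text{for }b<y\le y_1 .
\]
Next, \eqref{eq:closure} and \eqref{eq:moment} give $k(1)=1+o(1)$, while $\int_{y_1}^1|q|=o(1)$. Thus $K=m+1+o(1)$ for $y\ge y_1$. Lemma \ref{lem:meridian}(a) then gives $c=r(1+o(1))$ and $dc/dr=1+o(1)$ in this range.

It follows that $c$ increases from $0$ to $1$ as $r$ goes from $0$ to $1-b$. Define $\theta$ by $\cos\theta=c$, and put $X(r)=-\int_0^r\cot\theta\,dr$. Then $\sin\theta\asymp\rho/\sqrt y$ and $\kappa\asymp\rho/y$, and $X\to-\infty$ as $r\to1-b$. The surface $\Gamma=\{x=X(r)\}$ is $C^2$ and strictly convex, and $K$ is the sum of its principal curvatures. Since $u(1)=0$, the function $K$ is $C^{1,\alpha}$ across the nose. So $\Gamma$ is $C^{3,\alpha}$ by Schauder regularity. The first two conditions in \eqref{eq:adm} hold with an absolute constant $M_0\ge1$, and hence so does \eqref{eq:gbound}.

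Along the meridian,
\begin{equation}\label{eq:metric}
\frac{ds}y=\frac{dy}{y\sin\theta}\asymp\frac{dt}{t\sqrt{b_*+t}} .
\end{equation}
Therefore $|u|+[u]\le CN$. By \eqref{eq:q0}, $\partial_sK=q\sin\theta=a\Lambda\rho y^{-3}u/g$, and $\Lambda/y\le C\sqrt b$. Consequently
\[
|\partial_sK|+[\partial_sK]\le CN\sqrt b\;\frac\rho{y^2}\le M_0\frac\rho{y^2}
\]
for small $\Ca$. Thus $\Gamma$ is $M_0$-admissible. We take $\Rey_0=\Rey_{M_0}$, so that Proposition \ref{prop:traction} applies.

\smallskip
\emph{Step 2. The map.}
Define
\begin{equation}\label{eq:map}
\tilde u=\frac{\sqrt a\,\Lambda}{2}\,\frac{\cD_\Gamma}{q_0\sin\theta}=\frac32\sqrt a\,g\,(1+e),\qquad\tilde b=\frac{b_*}a ,
\end{equation}
where we used \eqref{eq:traction2}. Then $\tilde b\in I$ and $\tilde u(1)=0$. By \eqref{eq:ratio},
\[
1\le\frac3{2\sqrt2}-o(1)\le\frac32\sqrt a\,\Bigl(\frac{J_0}J\Bigr)^{1/2}\le\frac32+o(1)\le2 .
\]
So \eqref{eq:gJ} and \eqref{eq:traction} give
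\[
1-C(b_*+t)\le\tilde u\le2+C(b_*+t).
\]
Moreover, $|\tilde u|+[\tilde u]\le C$ by \eqref{eq:gbound} and \eqref{eq:traction}. In view of \eqref{eq:metric}, this implies
\[
|\tilde u(t)-\tilde u(t')|\le C\operatorname{dist}(t,t')^\alpha .
\]
Here we use the seminorm when the distance is small, and the bound on $|\tilde u|$ otherwise. These constants depend only on $M_0$. We fix $N$ larger than all of them, and then we choose $\Ca_0$. The map $(u,b)\mapsto(\tilde u,\tilde b)$ now sends $\cK\times I$ into itself.

\smallskip
\emph{Step 3. Continuity.}
Fix $\Ca$ and let $(u_j,b_j)\to(u,b)$. The functions $q_0u_j$ converge boundedly and pointwise in $t$. So $a_j\to a$, and the angles $\theta_j$ converge uniformly. The fingers $\Gamma_j$ are bounded in $C^{3,\alpha}$ on bounded sets, and therefore converge to $\Gamma$ locally in $C^3$.

By Proposition \ref{prop:traction}, the velocities $v_j$ are bounded in $C^{2,\alpha}$ on bounded sets, up to the boundary. The two $H^1$ norms in \eqref{eq:flow} are also bounded. After extension across the boundary, any subsequence has a further subsequence along which $v_j$ converges locally in $C^2$ and $\nabla p_j$ converges locally uniformly. By Fatou's lemma the limit solves \eqref{eq:flow} for $\Gamma$. By uniqueness it is the solution of Proposition \ref{prop:traction}. Hence $\cD_{\Gamma_j}\to\cD_\Gamma$ and $\tilde u_j\to\tilde u$, locally uniformly in $t$.

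\smallskip
\emph{Step 4. The fixed point.}
The Schauder--Tychonoff theorem gives $(u,b)\in\cK\times I$ with $\tilde u=u$ and $ab=b_*$. By \eqref{eq:map},
\[
\partial_sK=a\,q_0u\sin\theta=\frac12a^{3/2}\Lambda\,\cD_\Gamma=\frac12\Bigl(\frac{b_*}A\Bigr)^{3/2}\cD_\Gamma=\Ca\,\cD_\Gamma .
\]
This is \eqref{eq:scalar}.
\end{proof}

The next theorem applies to the solutions just constructed and to any other admissible solution with a thin film. It assumes no relation between $b$ and $\Ca$.

\begin{theorem}\label{thm:law}
Let $d\in\{2,3\}$ and $M\ge1$, and let $A$ and $B$ be given by \eqref{eq:AB}. Consider a solution of \eqref{eq:flow}--\eqref{eq:normal} with $\Ca>0$ whose interface is $M$-admissible. If $b$ and $\Rey$ are sufficiently small, depending only on $M$, then:
\begin{itemize}
\item[(a)] the film thickness satisfies
\[
b=A(3\Ca)^{2/3}+O(\Ca^{4/3});
\]
\item[(b)] the liquid pressure at the nose satisfies
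\[
-\Ca\;p(0)=(d-1)\bigl(1+B(3\Ca)^{2/3}\bigr)+O(\Ca);
\]
\item[(c)] for $b<y\le1$,
\[
\sin\theta=\sqrt{\frac{2b}AW\Bigl(\frac yb\Bigr)}\,\bigl(1+O(y)\bigr),\qquad K=d-1+O\bigl(b+(b/y)^{3/2}\bigr).
\]
\end{itemize}
The implied constants depend only on $M$, $d$, and $\alpha$.
\end{theorem}

\begin{proof}
Put $\lambda=3\Ca/\Lambda$. By the uniqueness in Proposition \ref{prop:traction}, equation \eqref{eq:scalar} holds. With \eqref{eq:traction2} and $g\asymp1$, it gives
\begin{equation}\label{eq:qeq}
q=\frac{dK}{dy}=\lambda q_0\bigl(g+O(y)\bigr).
\end{equation}
Inserting this in \eqref{eq:closure} and using \eqref{eq:moment}, we obtain
\[
(1-b)^m=\lambda\Bigl(\int_b^1q_0g\,dy+O(b)\Bigr).
\]
Hence $\lambda\asymp1$ for small $b$.

Let $Z=J/J_0$. For $y\in(b,1]$, let $\nu_y$ be the probability measure $(y-t)q_0(t)\,dt/J_0(y)$ on $(b,y)$. Integrating \eqref{eq:qeq} twice and using \eqref{eq:moment} gives
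\[
Z(y)=\lambda\int g\,d\nu_y+O(b).
\]
In particular $Z\asymp1$, so \eqref{eq:gJ} applies and $g=Z^{-1/2}+O(y)$. A further use of \eqref{eq:moment} yields
\[
Z(y)=\lambda\int Z^{-1/2}\,d\nu_y+O(b).
\]
Let $Z_+$ and $Z_-$ be the supremum and the infimum of $Z$. Then
\[
Z_+\le\lambda Z_-^{-1/2}(1+Cb),\qquad Z_-\ge\lambda Z_+^{-1/2}(1-Cb).
\]
Dividing the first inequality by the second gives $Z_+/Z_-=1+O(b)$. Hence $Z=\lambda^{2/3}(1+O(b))$.

Since $b<y$, equation \eqref{eq:qeq} becomes $q=\lambda^{2/3}q_0(1+O(y))$. Now \eqref{eq:closure}, \eqref{eq:moment}, and $\int_b^1q_0=1+O(b^{3/2})$ show that $\lambda=1+O(b)$. Thus
\begin{equation}\label{eq:final}
3\Ca=\Bigl(\frac bA\Bigr)^{3/2}(1+O(b)),\qquad q=q_0\bigl(1+O(y)\bigr),\qquad g=1+O(y).
\end{equation}
The first relation proves (a). The last, together with $g\asymp1$, proves the first formula in (c).

By \eqref{eq:q0} and \eqref{eq:final},
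\[
\int_b^1|q|\,y^2\,dy=O(b^{3/2}),\qquad\int_b^1q\,y\,dy=\frac{Bb}A+O(b^{3/2}).
\]
Expanding $(1-y)^{m+1}$ in \eqref{eq:closure} therefore gives
\[
\int_b^1q\,dy=1-mb+(m+1)\frac{Bb}A+O(b^{3/2}).
\]
So the curvature at the nose is
\[
K|_{y=1}=\frac m{1-b}+\int_b^1q\,dy=(d-1)\Bigl(1+\frac{Bb}A\Bigr)+O(b^{3/2}).
\]
Since $\int_y^1|q|\le C(b/y)^{3/2}$, this completes the proof of (c). Finally, $|\nabla v|\le C$ at the nose, so \eqref{eq:normal} gives $-\Ca\,p(0)=K|_{y=1}+O(\Ca)$. Part (b) now follows from (a).
\end{proof}

\section{Example: a slow finger in physical units}\label{sec:example}

\begin{corollary}\label{cor:physical}
Fix $\varrho,\mu,\sigma,R>0$. For every sufficiently small $U>0$ there is a steady convex gas finger of speed $U$ that solves the free boundary Navier--Stokes equations. Let $h_\infty$ be its film thickness, $U_{\rm mean}$ the mean liquid velocity ahead of it, and $\delta p$ the pressure drop across its nose. As $U\to0$,
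\begin{align*}
h_\infty&=AR\Bigl(\frac{3\mu U}\sigma\Bigr)^{2/3}+O(U^{4/3}),\\
1-\frac{U_{\rm mean}}U&=(d-1)A\Bigl(\frac{3\mu U}\sigma\Bigr)^{2/3}+O(U^{4/3}),\\
\delta p&=\frac{(d-1)\sigma}R\Bigl(1+B\Bigl(\frac{3\mu U}\sigma\Bigr)^{2/3}\Bigr)+O(U).
\end{align*}
\end{corollary}

\begin{proof}
Both $\Ca$ and $\Rey$ are proportional to $U$, so Theorems \ref{thm:existence} and \ref{thm:law} apply for small $U$. We have $h_\infty=Rb$ and $\delta p=-(\mu U/R)\,p(0)$, and the mean value of $v_P$ is $(1-b)^{d-1}$.
\end{proof}

The numerical integration of \eqref{eq:LL} in \cite{Bretherton} gives $A\approx0.643$ and $B\approx1.8$. These values play no role in the proofs. For the tube, the second formula is Bretherton's prediction $1.29\,(3\Ca)^{2/3}$ for the fraction of liquid left behind, and the third is his formula for the front meniscus. For the channel, the first and third formulas are those of Park and Homsy \cite{PH} for a straight front, with $h_\infty\approx1.337\,R\,\Ca^{2/3}$.

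\section{Discussion: possible extension to closed bubbles}\label{sec:discussion}

A long closed bubble has a second meniscus at its rear. According to the formal theory \cite{Bretherton}, the front fixes the film thickness, and the rear is described by a solution of the differential equation in \eqref{eq:LL} that approaches $1$ with damped oscillations. There the interface is not convex, $y$ is not a coordinate, and $y-b$ changes sign. An extension of Proposition \ref{prop:traction} would need the envelope of these oscillations as its weight, and the contraction of ratios would have to be replaced by a shooting argument. We have not carried this out.

Two questions about the semi-infinite finger also remain open. We have not shown that the admissible solution is unique for a given $\Ca$. Nor have we excluded solutions that violate \eqref{eq:adm}.

\appendix

\section{Proof of Lemma \ref{lem:linear}}\label{app:linear}

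We use three standard facts.

\smallskip
(i) For $\varphi\in\cW$, integration by parts \cite[\S3.1.1]{Grisvard} and the convexity of the finger give
\begin{equation}\label{eq:korn}
2\|\sym\varphi\|_{L^2}^2=\|\nabla\varphi\|_{L^2}^2+\int_\Gamma\varphi\cdot(\nabla_\Gamma n)\varphi\ \ge\ \|\nabla\varphi\|_{L^2}^2 .
\end{equation}

(ii) A field in $\cW$ has constant flux along each end of $\Omega$, and this flux is zero because the field is square integrable. Cutting off and correcting the divergence on cells of unit length \cite[Chapters III and VI]{Galdi} shows that fields of bounded support are dense in $\cW$.

\smallskip
(iii) The Stokes system satisfies local Schauder estimates \cite{ADN,SS}. Let $\Omega_2$ be a ball of radius $2$, or the part of it above a $C^{3,\alpha}$ graph through its center. Let $\Omega_1$ be the part of $\Omega_2$ in the concentric ball of radius $1$. Suppose that $(w,\pi)$ is a weak solution of $-\Delta w+\nabla\pi=F$, $\nabla\cdot w=0$ in $\Omega_2$. On the graph, suppose either that $w=0$ (and put $G=0$), or that $w\cdot n=0$ and $(T(w,\pi)n)_{\tan}=G$. Then
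\[
\|w\|_{C^{2,\alpha}(\Omega_1)}+\|\nabla\pi\|_{C^\alpha(\Omega_1)}\le C\bigl(\|w\|_{H^1(\Omega_2)}+\|F\|_{C^\alpha(\Omega_2)}+\|G\|_{C^{1,\alpha}}\bigr),
\]
where $C$ depends only on the $C^{3,\alpha}$ norm of the graph.

\smallskip
The weighted argument below is a form of Saint-Venant's principle; compare \cite[Chapter VI]{Galdi}. We normalize $\|(F,G)\|_{**}=1$ and write $\|\cdot\|$ for the norm of $L^2(\Omega)$.

\medskip
\emph{Step 1. Existence.}
Let $\omega=\omega(x)>0$ be bounded, and constant on $\{h\ge y_*\}$. Integrating from the wall on each cross-section, and using the trace theorem on $\{h\ge y_*\}$, we obtain
\begin{equation}\label{eq:poincare}
\|\omega\ell^{-1}\varphi\|+\|\omega\ell^{-1/2}\varphi\|_{L^2(\Gamma)}\le C\|\omega\nabla\varphi\|,\qquad\varphi\in\cW .
\end{equation}
Put
\[
S(\omega)^2=\|\omega\ell F\|^2+\|\omega\ell^{1/2}G\|_{L^2(\Gamma)}^2 .
\]
The cross-sections of the film have measure $\asymp h$, and the part of the core with $x\le0$ is bounded. Therefore
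\begin{equation}\label{eq:data}
S(\omega)^2\le C\int_{\{h\le y_*/2\}}\omega^2\rho^2\,\frac{dx}h+C\sup_{\{h\ge y_*/2\}}\omega^2 .
\end{equation}
Since $h'\ge\rho/(M\sqrt h)$, we have $S(1)\le C$. By \eqref{eq:korn}, \eqref{eq:poincare}, and the Lax--Milgram lemma, there is a unique $w\in\cW$ such that
\begin{equation}\label{eq:weak}
2\int_\Omega\sym w:\sym\varphi=\int_\Omega F\cdot\varphi-\int_\Gamma G\cdot\varphi\qquad\text{for all }\varphi\in\cW ,
\end{equation}
and $\|\nabla w\|\le C$. By uniqueness, $w$ is symmetric. In view of (ii), \eqref{eq:weak} is the weak form of \eqref{eq:linear}, with $\pi$ given by de Rham's theorem.

\medskip
\emph{Step 2. A weighted energy estimate.}
Suppose in addition that, for some $\varepsilon\in(0,1)$,
\begin{equation}\label{eq:weight}
h|\omega'|+h^2|\omega''|\le\varepsilon\omega .
\end{equation}
In the film, write $w=w_1e_x+w_2e_r$ and introduce the stream function
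\[
\psi(x,y)=\int_0^y(1-t)^mw_1(x,t)\,dt .
\]
Then $r^mw_1=\partial_y\psi$ and $r^mw_2=\partial_x\psi$. Also, $\psi$ vanishes on the wall and, by (ii), on $\Gamma$. For $j=1,2$ put
\[
w^{(j)}=\omega^jw+(\omega^j)'\,r^{-m}\psi\,e_r .
\]
In the film this field has stream function $\omega^j\psi$, and elsewhere it is a constant multiple of $w$. Hence $w^{(j)}\in\cW$, and $w^{(j)}=\omega^jw$ on $\Gamma$.

On each cross-section of the film, the $L^2$ norms of $w/h$ and $\psi/h^2$ are bounded by a constant times that of $\nabla w$. So \eqref{eq:weight} gives
\[
\|\nabla w^{(1)}-\omega\nabla w\|+\|\omega^{-1}\nabla w^{(2)}-\omega\nabla w\|\le C\varepsilon\|\omega\nabla w\|,\qquad
\|\omega^{-1}\ell^{-1}w^{(2)}\|\le C\|\omega\nabla w\| .
\]
Applying \eqref{eq:korn} to $w^{(1)}$, we deduce
\[
2\int_\Omega\sym w:\sym w^{(2)}\ge2\|\sym w^{(1)}\|^2-C\varepsilon\|\omega\nabla w\|^2\ge(1-C\varepsilon)\|\omega\nabla w\|^2 .
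\]
For $\varphi=w^{(2)}$, the right-hand side of \eqref{eq:weak} is at most $CS(\omega)\|\omega\nabla w\|$. We fix $\varepsilon$ small, depending only on $M$, and conclude that
\begin{equation}\label{eq:energy}
\|\omega\nabla w\|\le CS(\omega).
\end{equation}

\medskip
\emph{Step 3. Choice of the weight.}
Let $\chi$ be smooth, with $0\le\chi\le1$, $\chi=1$ on $[0,y_*/2]$, and $\chi=0$ on $[y_*,\infty)$. Given $x_0\in\mathbb R$, put
\[
\eta(x)=\int_{x_0}^x\frac{\chi(h)}h\,dx',\qquad\omega=\frac1{\cosh(\delta\eta)} .
\]
We have $h|\eta'|+h^2|\eta''|\le C$, so \eqref{eq:weight} holds for a small $\delta>0$ depending only on $M$.

Choose $h_0\le y_*/2$ with $4M\sqrt{h_0}\le\delta$, and assume $b\le h_0/2$. Where $h\le h_0$,
\[
0\le(\log\rho)'\le\frac{2M}{\sqrt h}\le\frac\delta2\,\eta' .
\]
Where $h\ge h_0$, we have $h_0/2\le\rho\le1$. It follows that
\[
\omega(x)\rho(x)\le C\rho(x_0)\,e^{-\delta|\eta(x)|/2}\qquad\text{for all }x .
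\]
Since $dx/h=d\eta$ on $\{h\le y_*/2\}$ and $\rho\asymp1$ in the core, \eqref{eq:data} gives $S(\omega)\le C\rho(x_0)$. On the slab $\{|x-x_0|<\ell(x_0)\}$ we have $\omega\asymp1$. Hence \eqref{eq:poincare} and \eqref{eq:energy} yield
\begin{equation}\label{eq:local}
\int_{\Omega\cap\{|x-x_0|<\ell(x_0)\}}\bigl(|\nabla w|^2+\ell^{-2}|w|^2\bigr)\le C\rho(x_0)^2 .
\end{equation}

\medskip
\emph{Step 4. Pointwise bounds.}
The region in \eqref{eq:local} has volume $\asymp\ell(x_0)^2$, and the integrand is symmetric. So the mean of the integrand over the liquid part of any ball of radius $\asymp\ell(x_0)$, centered in $\overline\Omega$ and contained in the slab, is at most $C\rho(x_0)^2/\ell(x_0)^2$.

After dilation by $1/\ell(x_0)$, the wall and the interface are uniformly $C^{3,\alpha}$ and uniformly separated. This follows from \eqref{eq:hbounds} and the remarks after it. Applying (iii) on small balls gives
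\[
\|w\|_{2,x_0}+\ell(x_0)^2\|\nabla\pi\|_{0,x_0}\le C\rho(x_0).
\]
Together with Step 1, this proves the lemma.\qed

\section{Proof of Lemma \ref{lem:lub}}\label{app:lub}

To a stream function $\Psi$ we associate the divergence-free field
\[
V=V_1e_x+V_2e_r,\qquad V_1=r^{-m}\Psi_y,\qquad V_2=r^{-m}\Psi_x .
\]
The constant field $e_x$ has the stream function
\[
\phi(y)=\int_b^y(1-t)^m\,dt .
\]
So $V\cdot n=e_x\cdot n$ holds whenever $\Psi=\phi$ on $\Gamma$.

\medskip
\emph{Step 1. The ansatz in the film.}
Put $\Phi(x)=\phi(h(x))$ and $f(z)=(3z^2-z^3)/2$, and define
\[
\Psi=\Phi(x)f(y/h),\qquad P=P_0(x)-\Psi_{xy},\qquad P_0'=-3\Phi/h^3 ,
\]
with $P_0=0$ at the point where $h=y_*$. Since $f(0)=f'(0)=0$ and $f(1)=1$, both velocity conditions hold exactly. Since $f'''=-3$ and $f''(1)=0$,
\begin{equation}\label{eq:cancel}
\Psi_{yyy}=P_0'\quad\text{in the film},\qquad\Psi_{yy}=0\quad\text{on }\Gamma .
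\end{equation}
By \eqref{eq:hbounds} and $\rho\le h$,
\[
\Phi=\cO_3(\rho),\qquad\Phi'=\cO_2(\rho h^{-1/2}),\qquad\Phi''=\cO_1(\rho h^{-1}),
\]
and also $\partial_x(y/h)=\cO_2(h^{-1/2})$ and $\partial_x^2(y/h)=\cO_1(h^{-1})$. Hence
\begin{equation}\label{eq:Psi}
\partial_x^i\partial_y^j\Psi=\cO_{3-i}\bigl(\rho h^{-j-i/2}\bigr),\qquad0\le i\le2,\quad0\le j\le3 .
\end{equation}
In particular, $V=\cO_2(\rho/h)$ and $\Psi_{xxx}=\cO_0(\rho/h^2)$.

\medskip
\emph{Step 2. The interior residual.}
We have $\partial_r=-\partial_y$ and $r^{-m}=1+\cO_0(h)$. By \eqref{eq:Psi},
\[
(\Delta V)\cdot e_x=\Psi_{yyy}+\cO_0(\rho/h^2),\qquad(\Delta V)\cdot e_r=\Psi_{xyy}+\cO_0(\rho/h^2).
\]
On the other hand, \eqref{eq:cancel} gives $\partial_xP=\Psi_{yyy}-\Psi_{xxy}$, and $\partial_rP=\Psi_{xyy}$. Since $\Psi_{xxy}=\cO_0(\rho/h^2)$, we obtain $\Delta V-\nabla P=\cO_0(\rho/h^2)$.

\medskip
\emph{Step 3. The traction.}
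Put $\Sigma=\partial_rV_1+\partial_xV_2$. By \eqref{eq:cancel} and \eqref{eq:Psi}, the restrictions to $\Gamma$ satisfy
\[
\Sigma=\cO_1(\rho/h),\qquad\partial_xV_1,\ \partial_rV_2,\ \Psi_{xy}=\cO_1(\rho h^{-3/2}),\qquad\sin\theta=\cO_1(h^{1/2}).
\]
The tangential traction points along the meridian, and its component is
\[
\cos2\theta\;\Sigma+\sin2\theta\,(\partial_xV_1-\partial_rV_2)=\cO_1(\rho/h).
\]
The normal traction is
\[
n\cdot T(V,P)n=-P_0+\Psi_{xy}+2\cos^2\theta\,\partial_rV_2+2\sin^2\theta\,\partial_xV_1+\sin2\theta\;\Sigma .
\]
Along $\Gamma$ we have $\partial_s=\cos\theta\,\partial_x+\sin\theta\,\partial_y$. By \eqref{eq:Psi}, the $s$-derivatives of $\Psi_{xy}$, $\partial_xV_1$, and $\partial_rV_2$ are $\cO_0(\rho/h^2)$. Since $\partial_s\theta=\cO_0(1)$, it follows that
\[
\partial_s\bigl(n\cdot T(V,P)n\bigr)=\frac{3\Phi\cos\theta}{h^3}+\cO_0(\rho/h^2)=\frac{3\rho}{h^3}+\cO_0(\rho/h^2).
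\]
The last equality uses $\Phi=\rho+\cO_0(\rho h)$ and $\cos\theta=1+\cO_0(h)$.

\medskip
\emph{Step 4. Extension to the core.}
In the core, all the asserted bounds are of order one. Let $\zeta(y)$ be a smooth function that vanishes near $y=0$ and equals $1$ for $y\ge y_*$, and put $\Psi_c=\zeta\phi$. The corresponding field is smooth, vanishes near the wall, and equals $e_x$ for $y\ge y_*$.

We pass from $\Psi$ to $\Psi_c$ by a partition of unity in $x$ on $\{y_*\le h\le2y_*\}$. There both stream functions equal $\phi$ on $\Gamma$ and vanish with their gradients on the wall, so the velocity conditions are preserved. On $\{1\le x\le2\}$ we pass in the same way from $\Psi_c$ to the stream function $\Psi_P$ of $v_P$ that vanishes on the wall. Both equal $(1-b)^{m+1}/(m+1)$ on the axis. Near the axis their difference is $r^{m+1}$ times a polynomial in $r^2$, so the resulting field is smooth there.

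We join the film pressure, the zero pressure, and the Poiseuille pressure with the same partitions of unity. The resulting pair has all the required properties.\qed

\end{document}
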